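\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,times,tikz-cd}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
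\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\bD}{\mathbf{D}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sol}{Sol}
\DeclareMathOperator{\Ish}{Ish}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\colim}{colim}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Mod}{\mathfrak{M}\mathrm{od}}
\newcommand{\sHom}{\operatorname{\mathcal{H}om}}
\newcommand{\msh}{\operatorname{\mu sh}}
\newcommand{\mhom}{\operatorname{\mu hom}}
\newcommand{\tmhom}{\operatorname{t\mu hom}}
\newcommand{\mRH}{\operatorname{\mu RH}}
\newcommand{\Perv}{\operatorname{\P erv}}
\newcommand{\Pmsh}{\operatorname{\P\mu sh}}
\newcommand{\Emsh}{\operatorname{E\mu sh}}

\title[The derived and irregular microlocal Riemann-Hilbert correspondence]{The derived and irregular microlocal \\ Riemann-Hilbert correspondence}
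\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
C\^ot\'e, Kuo, Nadler and Shende identified the abelian category of regular holonomic microdifferential modules on a complex contact manifold with perverse microsheaves. We extend their equivalence to derived categories and remove the hypothesis of regularity. Complexes of holonomic modules correspond to constructible filtered microsheaves, taken up to bounded shifts of the filtration.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a complex manifold $X$, the Riemann-Hilbert correspondence is a theorem about derived categories: taking solutions identifies complexes of $\cD$-modules with regular holonomic cohomology and constructible complexes of sheaves \cite{Kas84, Meb}. D'Agnolo and Kashiwara extended it to all holonomic modules, replacing sheaves by enhanced ind-sheaves, which remember how fast solutions grow \cite{DK16}. The image of their functor was described by Mochizuki \cite{Moc} and by Ito \cite{Ito}.

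The microlocal theory lives on a complex contact manifold $V$, where Kashiwara's algebroid $\cE_V$ of microdifferential operators \cite{Kas96} takes the place of $\cD_X$. Building on the work of Andronikof \cite{AndRH} and Waschkies \cite{Was} for $V=\P^*X$, C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS2} constructed an equivalence
\begin{equation}\label{eq:abelian}
\mRH_V:\Perv_V^{op}\xrightarrow{\sim}\Mod_{rh}(\cE_V)
\end{equation}
from their perverse microsheaves \cite{CKNS1} to regular holonomic modules. This concerns abelian categories only, and regular modules only. Our main theorem removes both restrictions.

\begin{theorem}[\ref{thm:regular}, \ref{thm:irregular}]\label{thm:main}
On every complex contact manifold $V$ there is a commutative square of sheaves of stable $\infty$-categories
$$
\begin{tikzcd}[column sep=large]
(\Pmsh^b_{V,\C-c})^{op}\ar[r,"\sim"]\ar[d,hook] & D_{rh}(\cE_V)\ar[d,hook]\\
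(\Emsh_{V,\C-c})^{op}\ar[r,"\sim"] & D_{hol}(\cE_V)
\end{tikzcd}
$$
whose rows are $t$-exact equivalences. The top row is the unique exact extension of \eqref{eq:abelian}.
\end{theorem}

On the right stand the locally bounded complexes of $\cE_V$-modules with regular holonomic, respectively holonomic, cohomology. At the top left are the complex constructible microsheaves with perfect microstalks of \cite{CKNS1}.

The category at the bottom left is introduced in Section \ref{sec:enhanced}. An \emph{enhanced microsheaf} is a microsheaf in the sense of Nadler and Shende \cite{NS}, with coefficients in $\R$-filtered complexes; morphisms may shift the filtration by a locally bounded amount. It is constructible if it comes, locally and in some Darboux chart, from a $\C$-constructible enhanced ind-sheaf. No differential operators enter this definition. The left vertical arrow equips a microsheaf with the trivial filtration.

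The passage to complexes rests on a microlocal form of Beilinson's theorem \cite{Bei}.

\begin{theorem}[\ref{thm:modules}, \ref{thm:regular}, \ref{thm:irregular}]\label{thm:beilinson-intro}
Each of the four sheaves $\cS$ in Theorem \ref{thm:main} is the sheafification of the presheaf $U\mapsto D^b(\cS(U)^\heartsuit)$.
\end{theorem}

\begin{remark}
The authors of \cite{CKNS2} point out that a category of microsheaves with prescribed support need not be the derived category of its heart. For instance, on the Legendrian $\P^*_0\C^n$ with $n\geq2$, the heart is the category of vector spaces, while its simple object has endomorphisms $H^*(S^{2n-1})$. Theorem \ref{thm:beilinson-intro} avoids this by letting supports grow and then sheafifying. Since equivalences of sheaves preserve supports, Theorem \ref{thm:main} does hold with any prescribed support.

Ordinary microsheaves cannot classify irregular modules. On $\P^*\C$ the modules $\cE/\cE(t^2\partial_t-c)$, $c\neq0$, are distinguished by the exponential factors $e^{\pm2\sqrt{c\tau}}$ of their formal Fourier transforms. Being related by dilations, they all define the same local system on $\dot T^*_0\C$.
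\end{remark}

Let us place the result among earlier work. For regular modules on $\P^*X$, a comparison of Ext sheaves with $\mhom$ follows from \cite{KK, And}. It does not provide a functor which can be glued: already on $T^*X$, lifting the action of microdifferential operators to the derived category is a substantial problem \cite{Gui}. In the symplectic setting, derived comparisons are known for pairs of smooth Lagrangians \cite{GuSa} and for hypertoric category $\cO$ \cite{CGH}. The quotient by torsion objects that we use goes back to Tamarkin (see \cite{GS}), and filtered descriptions of irregular sheaves on a manifold appear in \cite{Kuw, Sch}. We do not discuss the application to $\mathcal W$-modules given in \cite{CKNS2}.

\vspace{2mm}
The proof is arranged so that no higher coherence need be checked by hand. In a generic Darboux chart, the stalk of a holonomic $\cE$-module is a holonomic $\cD$-module \cite{KK, Bj93}. We show that in each of our categories, extensions between such objects come from extensions of these $\cD$-modules. In Section \ref{sec:germs} we adapt Beilinson's method to analytic germs and prove that the latter extensions can be effaced. The universal property of $D^b$ then extends any equivalence of hearts (Section \ref{sec:derived}).

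In the irregular case the equivalence of hearts must first be constructed. By \eqref{eq:abelian}, the microsheaf underlying a perverse enhanced microsheaf determines a module over the operators of infinite order. The key calculation is Proposition \ref{prop:key}: a morphism of microsheaves lifts to the enhanced category exactly when the corresponding morphism of modules has finite order, even if source and target are given in different charts. The filtration therefore singles out a holonomic $\cE_V$-submodule.

\vspace{2mm}\noindent{\bf Notation and conventions.} We write $\dim_\C V=2n-1$, and $\gamma:\tilde V\to V$ for the symplectization. Operations on sheaves are derived. In a stable category, $\Hom$ is the complex of morphisms and $\Hom^j$ its cohomology. We put $\Sol(M)=\sHom_{\cD_X}(M,\cO_X)$, and shift the perverse $t$-structure by $n$ so that $\Sol(M)$ is perverse for a holonomic module $M$. A sheaf and its microlocalization are denoted by the same letter. Since manifolds are hypercomplete, equivalences of sheaves of categories can be detected on stalks. For standard facts on $\cD$- and $\cE$-modules we refer to \cite{Bj93, Kas03}.

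\section{Microsheaves and $\cE$-modules on complex contact manifolds}

Here we collect what we need from \cite{CKNS1, CKNS2} and from the classical theory.

\subsection{Generic position}
A \emph{chart} at $p\in V$ is a contact embedding of a neighborhood of $p$ into $\P^*X$, where $X\subset\C^n$ is a ball. We write $x\in X$ for the image of $p$; the twists by $w_2(X)$ of \cite{CKNS2} are trivialized by the coordinates. The chart is \emph{generic} for a Legendrian germ $\Lambda$ if $\Lambda\cap\P^*_xX\subset\{p\}$ near $p$. Two charts are \emph{transverse} if their fibers through $p$ have no common nonzero tangent vector.

\begin{lemma}[{cf.\ \cite[\S I.6]{KK}}]\label{lem:generic}
Given a Legendrian germ and finitely many charts at $p$, some chart is generic for the former and transverse to the latter.
\end{lemma}

\begin{proof}
We may assume $n\geq2$. Let $\xi_p$ be the contact hyperplane. The tangent cones of the Legendrian and of the given fibers cut out a subvariety of dimension at most $n-2$ in $\P(\xi_p)=\P^{2n-3}$. The symplectic group acts transitively on this space, so by Kleiman transversality a general Lagrangian $\P^{n-2}$ misses the subvariety. Every Lagrangian plane is tangent to the fiber of some chart, because linear symplectic maps lift to the contactization of $\xi_p$.
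\end{proof}

\begin{theorem}[{\cite[Theorem 5.1.1]{KK}, \cite[\S8.6]{Bj93}}]\label{thm:finite}
Let $\cM$ be a germ at $p$ of a holonomic $\cE$-module, in a chart generic for its support. Then $M=\cM_p$ is a holonomic $\cD_{X,x}$-module, its characteristic variety meets $\P^*_xX$ at most in $p$, and $M\to\cE_{X,p}\otimes_{\cD_{X,x}}M$ is bijective. If $\cM$ is regular, so is $M$.
\end{theorem}

We call the $\cD_{X,x}$-modules obtained in this way \emph{$p$-local}. The theorem is usually quoted for regular modules, so we include a proof of the general case in Appendix \ref{app}.

\subsection{Integral transforms}
Let $\cC$ be a compactly generated $\C$-linear stable symmetric monoidal category. The canonical Maslov datum of \cite{CKNS1} defines a sheaf of categories $\msh_{\tilde V}(\cC)$ \cite{NS}; we omit $\cC$ when it is $\C\text{-mod}$. The objects of $\gamma_*\msh_{\tilde V}$ with complex analytic Lagrangian support and perfect microstalks form $\Pmsh^b_{V,\C-c}$. The degrees of microstalks define a $t$-structure on it, with heart $\Perv_V$ \cite{CKNS1}. Every object is locally bounded, since its support has locally finitely many components.

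Let $q_1,q_2$ be the projections of $X\times Y$. For $\cC$-valued sheaves $F_1$ on $X$ and $F_2$ on $Y$, put
$$\sH(F_1,F_2)=\sHom(q_1^*F_1,q_2^!F_2),$$
regarded as a sheaf of complexes of vector spaces. It is characterized by $\Hom(L,\sH(F_1,F_2))=\Hom(L\circ F_1,F_2)$ for ordinary sheaves $L$. When $X=Y$, the sheaf of microlocal morphisms from $F_1$ to $F_2$ is $\mhom(\C_\Delta,\sH(F_1,F_2))$; see \cite[Theorem 6.1.2]{KS} and \cite{NS}.

Take two charts at $p$, with bases $X$ and $Y$. For any $\cC$, the change of chart is convolution with an ordinary microsheaf $\cK$ of rank one on the graph of the contact transformation \cite[Sections 3 and 5]{CKNS2}. If the charts are equal, $\cK$ is represented by the sheaf $K=\C_\Delta$. If they are transverse, the graph is the conormal bundle of a smooth hypersurface $Z\subset X\times Y$. Near the $\C^\times$-orbit $O$ of the graph which lies over $p$, a microsheaf of rank one is determined by its degree and its monodromy along $O$. So after shrinking $X$ and $Y$, the kernel $\cK$ is represented by a shift $K$ of the direct image of a rank one local system on the complement of $Z$. In either case we put
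$$\mu_K(\cG)=\Gamma(O,\mhom(K,\cG)).$$

\begin{lemma}\label{lem:kernel}
For equal or transverse charts, the complex of morphisms from $F_1$ to $F_2$ in the stalk $(\gamma_*\msh_{\tilde V}(\cC))_p$ is $\mu_K(\sH(F_1,F_2))$. This is natural in $F_1$, $F_2$ and in the coefficients.
\end{lemma}

\begin{proof}
The kernel $K$ satisfies the hypotheses of \cite[Theorem 7.2.1]{KS} on $\C^\times$-invariant open sets, so $K\circ F_1$ represents $F_1$ in the second chart. We must therefore compute the sections of $\mhom(\C_\Delta,\sH(K\circ F_1,F_2))$ over $\gamma^{-1}(p)$. Let $\Psi$ be right adjoint to $(-)\circ K:\sh(Y\times Y)\to\sh(X\times Y)$. Associativity of convolution gives $\sH(K\circ F_1,F_2)=\Psi\sH(F_1,F_2)$. The cited theorem, applied to the kernel $K\boxtimes\C_\Delta$ of $(-)\circ K$, identifies $\mhom(\C_\Delta,\Psi\cG)$ with $\mhom(K,\cG)$.
\end{proof}

Let $\cR=\Omega_X\boxtimes_\cO\cO_Y[n]$, with $\cD_X$ acting on the right and $\cD_Y$ on the left. For coherent $\cD$-modules $M_1$ on $X$ and $M_2$ on $Y$, and any such bimodule $\cG$, write
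$$\Theta(\cG)=\sHom_{\cD_Y}(M_2,\cG\otimes_{\cD_X}M_1).$$
The relative Poincar\'e lemma gives $\cR\otimes_{\cD_X}\cO_X=q_2^!\cO_Y$. Composing with a solution $M_1\to\cO_X$ thus defines a morphism, natural in $M_1$ and $M_2$,
\begin{equation}\label{eq:kappa}
\kappa:\Theta(\cR)\to\sH(\Sol M_1,\Sol M_2).
\end{equation}
For $M_1=\cD_X$ and $M_2=\cD_Y$, it turns $h\in H^0\mu_K(\cR)$ into a microlocal morphism $I_h:\cK\circ\cO_X\to\cO_Y$. This is integration against the kernel $h$, as in \cite[\S11.4]{KS}.

\subsection{The abelian correspondence}
Write $\tmhom$ for Andronikof's tempered microlocalization. The next statement records \eqref{eq:abelian} together with its construction.

\begin{theorem}[{\cite[Section 7]{CKNS2}, \cite{And, Was}}]\label{thm:abelian}
The change of chart for $\cE_V$-modules is tensor product with the bimodule $\cH=\gamma_*\tmhom(\cK,\cR)$, which lies in degree zero and is locally free of rank one on each side. In a chart, the equivalence \eqref{eq:abelian} is $\cF\mapsto\gamma_*\tmhom(\cF,\cO_X)$; it takes $\Sol(M)$ to $\cE_X\otimes_{\cD_X}M$ for regular holonomic $M$. These local functors are glued by the isomorphisms
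\begin{equation}\label{eq:glue}
\cH\otimes_{\cE_X}\mRH_X(\cF)\xrightarrow{\sim}\mRH_Y(\cK\circ\cF),\qquad h\otimes v\mapsto I_h\circ(\cK\circ v).
\end{equation}
\end{theorem}

The ring $\cE_X$ is flat over $\cD_X$, and the ring $\cE_X^\infty$ of operators of infinite order is faithfully flat over $\cE_X$ \cite{SKK}. Write $\cM^\infty=\cE^\infty\otimes_\cE\cM$. This extension of scalars replaces $\tmhom$ by $\mhom$ in the formulas above \cite{KK, And}. We obtain bimodules $\cH^\infty$ and a contravariant functor $\mRH^\infty$ from $\Perv_V$ to $\cE_V^\infty$-modules, again glued by \eqref{eq:glue}.

A section $m$ of a $\cD_X$-module $M$ defines $ev_m:\Sol(M)\to\cO_X$. For every holonomic $M$, the assignment $m\mapsto ev_m$ induces an isomorphism
\begin{equation}\label{eq:infty}
\cE_X^\infty\otimes_{\cD_X}M\xrightarrow{\sim}\mRH^\infty(\Sol M).
\end{equation}
Indeed, both sides depend only on $\cD_X^\infty\otimes M$, which is also induced from a regular module \cite[Theorem 5.2.1]{KK}.

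\section{Extensions of germs of holonomic $\cD$-modules}\label{sec:germs}

In this section $\cO$ and $\cD$ denote stalks at $0\in\C^n$, and $\cA$ is the category of either holonomic or regular holonomic $\cD$-modules. For $M,N\in\cA$, call a class in $\Ext^i_\cD(M,N)$ \emph{effaceable} if it is killed by an injection $N\to N'$ in $\cA$. By forming pushouts, one sees that any morphism $N\to N_1$ in $\cA$ takes effaceable classes to effaceable classes.

\begin{theorem}\label{thm:efface}
For $M,N\in\cA$ and $i>0$, every class in $\Ext^i_\cD(M,N)$ is effaceable.
\end{theorem}

For algebraic varieties this is Beilinson's theorem \cite{Bei}. We borrow his two main devices, logarithmic extensions and fibrations by curves.

\subsection{Localization}
Let $0\neq f\in\cO$ vanish at $0$. A module is \emph{$f$-local} if $f$ acts bijectively, and \emph{$f$-torsion} if its localization vanishes. The exact functors $N[1/f]$ and $N(!f)=\DD((\DD N)[1/f])$ preserve $\cA$ and kill $f$-torsion modules. The maps $N(!f)\to N\to N[1/f]$ have $f$-torsion kernels and cokernels. For $T\in\cA$ which is $f$-torsion,
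\begin{equation}\label{eq:orth}
\Ext^*_\cD(T,N[1/f])=0,\qquad\Ext^*_\cD(N(!f),T)=0,
\end{equation}
the first by localization and the second by duality. Let $H^0_fN$ and $H^1_fN$ be the kernel and cokernel of $N\to N[1/f]$.

\begin{lemma}\label{lem:lift}
Let $N\in\cA$. Every injection of $N[1/f]$ into an $f$-local $L\in\cA$ is the localization of an injection $N\to N'$ in $\cA$.
\end{lemma}

\begin{proof}
Push out the injection $N(!f)\to L(!f)$ along $N(!f)\to N$.
\end{proof}

\begin{lemma}\label{lem:log}
Every $N\in\cA$ admits an injection $N\to N'$ in $\cA$ inducing zero on $H^1_f$.
\end{lemma}

\begin{proof}
Let $m$ run over a finite set of generators of $N[1/f]$. Choose Bernstein-Sato equations $b(s)mf^s=P(s)mf^{s+1}$, and let $k$ bound the degrees of the polynomials $b\neq0$. Apply Lemma \ref{lem:lift} to $L=\bigoplus_{j\leq k}N[1/f]\log^jf$, and let $\bar N'\subset L$ be the image of $N'$. We must show that $m\in\bar N'$.

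Choose $r$ with $f^rm\log^jf\in\bar N'$ for all $j\leq k$. Iteration gives $B(s)mf^s=P_r(s)mf^{s+r}$, where $B(s)=b(s)\cdots b(s+r-1)$ vanishes at $s=0$ to some order $\nu\leq k$. Expand $f^s=\sum s^j\log^jf/j!$ and compare coefficients of $s^\nu$. On the left we find a nonzero multiple of $m$, and on the right an element of $\sum_{j\leq\nu}\cD f^rm\log^jf\subset\bar N'$.
\end{proof}

\subsection{Fibrations by discs}
Given $f$, choose coordinates $(z,t)\in\C^{n-1}\times\C$ with $f(0,t)\not\equiv0$, and let $q(z,t)=z$. Write $\cO',\cD',\cA'$ for the corresponding objects on $\C^{n-1}$. The functor $q^*P=\cO\otimes_{\cO'}P=(\cD/\cD\partial_t)\otimes_{\cD'}P$ is exact and takes $\cA'$ to $\cA$. Its derived right adjoint sends $N$ to the complex
$$Q(N)=[N\xrightarrow{\partial_t}N]$$
in degrees $0$ and $1$.

\begin{lemma}\label{lem:disc}
If $N\in\cA$ is $\cO$-coherent outside $\{f=0\}$, the cohomology of $Q(N)$ lies in $\cA'$.
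\end{lemma}

\begin{proof}
Represent $N$ on $X'\times\{|t|<\epsilon\}$, with $X'$ a polydisc. We may assume that $\{f=0\}$ lies in $\{|t|<\epsilon/2\}$ and meets $\{z=0\}$ only at the origin. Over the remaining annulus, $N$ is a connection of the form $d+C\,dt/t$, with $C$ a constant matrix. This formula extends $N$ to a module $\bar N$ on $X'\times\P^1$, meromorphic along $t=\infty$. It is holonomic, hence good \cite{Mal}, and is regular if $N$ is. Its direct image to $X'$ therefore has cohomology germs in $\cA'$.

Up to shift, the stalk of that direct image is $\Gamma(\P^1,\cG)$, where $\cG$ is the sheaf-theoretic restriction to $\{0\}\times\P^1$ of the relative de Rham complex of $\bar N$. By the Poincar\'e lemma, $\cG$ is locally constant on $\C^\times$. Solving $t\partial_t+C$ term by term on Laurent series shows that near $\infty$, the complex $\cG$ is the direct image of its restriction to $\C$. Hence $\Gamma(\P^1,\cG)=\Gamma(\C,\cG)=\cG_0=Q(N)$.
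\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:efface}]
We use induction on $n$, the case $n=0$ being trivial. Let $e\in\Ext^i_\cD(M,N)$.

\emph{Step 1: $M$ and $N$ are $f$-torsion.} As $q$ is finite on $\{f=0\}$, the direct image $q_+$ is an exact functor from $f$-torsion objects of $\cA$ to $\cA'$. It kills no nonzero object, as one sees on de Rham complexes. By Weierstrass division, $\cO[1/f]/\cO$ is flat over $\cO'$. So $G(P)=(\cO[1/f]/\cO)\otimes_{\cO'}P$ is exact in $P\in\cA'$, and there is an exact sequence $0\to q^*P\to(q^*P)[1/f]\to G(P)\to0$. The adjunction for proper direct images and \eqref{eq:orth} give
$$\Ext^j_{\cD'}(q_+M,P)=\Ext^{j+1}_\cD(M,q^*P)=\Ext^j_\cD(M,G(P)).$$
The unit $N\to G(q_+N)$ is injective, because $q_+$ is exact and faithful. By induction, an injection $q_+N\to P$ kills $q_+e$. Then the injection $N\to G(P)$ kills $e$.

\emph{Step 2: $M$ is $f$-torsion.} By \eqref{eq:orth}, $e$ lifts to the complex $[N\to N[1/f]]$, whose cohomology modules are $H^0_fN$ and $H^1_fN$. After the injection of Lemma \ref{lem:log}, its image in $\Ext^{i-1}(M,H^1_fN')$ vanishes. It then comes from $\Ext^i(M,H^0_fN')$, and Step 1 applies.

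\emph{Step 3: $M=\cO$.} Choose $f$ as in Lemma \ref{lem:disc}, and put $Q=Q(N)$. The class $e$ is adjoint to some $e':\cO'\to Q[i]$. By induction, an injection $H^0Q\to A$ in $\cA'$ kills the class of $Q$ in $\Ext^2(H^1Q,H^0Q)$, and so extends to $Q\to A$. Enlarging $A$, again by induction, we may assume that $Q\to A$ kills $e'$. This map is injective on $H^0$, so its cone is a module $B\in\cA'$.

Let $N'$ be the homotopy pushout of $N\leftarrow q^*Q\to q^*A$. It is an extension of $q^*B$ by $N$, so $N\to N'$ is an injection in $\cA$. The image of $e$ factors through $q^*\cO'\to q^*Q[i]\to q^*A[i]$, which is zero.

\emph{Step 4: the general case.} Since $\cA$ is closed under extensions, we may assume $i\geq2$. Choose $f$ so that $M$ is $\cO$-coherent outside $\{f=0\}$. Then $E=M[1/f]$ is a meromorphic connection. It is finite projective over $\cO[1/f]$, its dual $E^\vee$ lies in $\cA$, and for $f$-local $L$ we have
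$$\Ext^i_\cD(M,L)=\Ext^i_\cD(\cO,E^\vee\otimes L).$$
By Step 3, the class defined by $e$ for $L=N[1/f]$ is killed by an injection $E^\vee\otimes N[1/f]\to P$, where we may take $P$ to be $f$-local. Let $L$ be the pushout of
$$N[1/f]\leftarrow E\otimes E^\vee\otimes N[1/f]\hookrightarrow E\otimes P.$$
Then $N[1/f]\to L$ is injective. It kills $e$, because $E^\vee\otimes N[1/f]\to E^\vee\otimes L$ factors through $P$. By Lemma \ref{lem:lift} we may thus assume that $e$ dies in $N[1/f]$.

By \eqref{eq:orth}, the restriction of $e$ to $M(!f)$ now vanishes. So $e$ factors through the cone $C$ of $M(!f)\to M$, whose cohomology modules $H^{-1}C$ and $H^0C$ are $f$-torsion. By Step 2 we can kill the resulting class in $\Ext^{i-1}(H^{-1}C,N)$. After that, $e$ comes from $\Ext^i(H^0C,N)$, and Step 2 applies once more.
\end{proof}

\section{The derived correspondence}\label{sec:derived}

\subsection{Sheafified derived categories}
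Call a functor from an abelian category $\cA$ to a stable category \emph{exact} if it preserves finite sums and takes short exact sequences to fiber sequences. The functor $\cA\to D^b(\cA)$ is the universal exact functor \cite[\S7.4]{BCKW}, \cite{Kle}. In particular, $D^b$ commutes with filtered colimits.

From now on let $\star\in\{rh,hol\}$ and $\cA=\Mod_\star(\cE_V)$. Write $\bD(\cA)$ for the sheafification of $U\mapsto D^b(\cA(U))$. Its stalks are the categories $D^b(\cA_p)$. An exact morphism from $\cA$ to a sheaf of stable categories extends to $\bD(\cA)$, uniquely up to contractible choice.

\begin{proposition}\label{prop:criterion}
Let $\cS$ be a sheaf of stable categories on $V$, and $\Phi:\cA\to\cS$ a fully faithful morphism of sheaves of $\infty$-categories. Suppose that for every chart at every point $p$ there is a triangulated functor $\Sigma:D^b_\star(\cD_X)_x\to\cS_p$ such that
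\begin{enumerate}
\item[(a)] $\Sigma(M)\cong\Phi(\cE_X\otimes M)$, naturally in modules $M$;
\item[(b)] $\Ext^j_\cD(M,N)\to\Hom^j(\Sigma M,\Sigma N)$ is bijective for $p$-local $M,N$ and all $j$.
\end{enumerate}
Then $\Phi$ is exact, and its extension $\bD(\cA)\to\cS$ is fully faithful. An object is in the image if and only if each of its germs lies in the stable subcategory generated by $\Phi(\cA_p)$. Equivalently, each germ is a value of $\Sigma$ in some chart.
\end{proposition}

\begin{proof}
All the assertions can be checked on stalks. In a generic chart, a short exact sequence in $\cA_p$ is a short exact sequence of $p$-local $\cD$-modules. By (a), $\Phi$ takes it to two sides of a distinguished triangle. Mapping spaces in the image of $\Phi$ are discrete, so the null-homotopy of the composite is unique, and we have a fiber sequence. Thus $\Phi$ is exact.

We obtain a morphism of $\delta$-functors $\Ext^j_{\cA_p}(\cM,-)\to\Hom^j(\Phi\cM,\Phi(-))$, bijective for $j\leq0$. By dimension shifting, it is bijective for all $j$ provided each class in $\Hom^j(\Phi\cM,\Phi\cN)$, $j>0$, is killed by an injection of $\cN$. Choose a chart generic for both supports. By (b), the class is $\Sigma(e)$ for some $e\in\Ext^j_\cD(\cM_p,\cN_p)$. Theorem \ref{thm:efface} provides an injection $\cN_p\to N'$ killing $e$. By flatness, $\cN\to\cE_X\otimes N'$ is an injection, and it kills our class. Note that $N'$ need not be $p$-local.

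So $D^b(\cA_p)\to\cS_p$ is fully faithful, with image generated by $\Phi(\cA_p)$. By (a), this image contains all values of $\Sigma$. Conversely, any object of the image is built by shifts and cones from finitely many $\Phi(\cM_i)$. In a chart generic for all the $\cM_i$, condition (b) makes $\Sigma$ fully faithful on the triangulated category generated by their stalks. The object is therefore a value of $\Sigma$.
\end{proof}

\subsection{The regular case}

\begin{theorem}\label{thm:modules}
For $\star\in\{rh,hol\}$, the morphism $\bD(\Mod_\star(\cE_V))\to D_\star(\cE_V)$ is an equivalence.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:criterion} with $\Sigma=\cE_X\otimes_{\cD_X}(-)$. By coherence and flatness, $\Hom^j(\Sigma M,\Sigma N)=\Ext^j_{\cD_{X,x}}(M,\cE_{X,p}\otimes N)$. For $p$-local $N$ this is $\Ext^j_{\cD_{X,x}}(M,N)$.
\end{proof}

\begin{theorem}[Derived microlocal Riemann-Hilbert correspondence]\label{thm:regular}
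The morphism $\bD(\Perv_V)\to\Pmsh^b_{V,\C-c}$ is an equivalence. Consequently \eqref{eq:abelian} has a unique exact extension $(\Pmsh^b_{V,\C-c})^{op}\to D_{rh}(\cE_V)$, and this is a $t$-exact equivalence.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:criterion} with $\cS=(\Pmsh^b_{V,\C-c})^{op}$, with $\Phi$ inverse to \eqref{eq:abelian}, and with $\Sigma=\Sol$. Condition (a) is part of Theorem \ref{thm:abelian}. For (b), put $F=\Sol N$ and $G=\Sol M$, and consider Sato's triangle \cite[Proposition 4.4.2]{KS}:
$$\sHom(F,\C_X)_x\otimes G_x\to\sHom(F,G)_x\to\Gamma(\dot T^*_xX,\mhom(F,G)).$$
The middle term computes $\Ext^*_\cD(M,N)$ by the classical correspondence. The last is the complex of morphisms at $p$, since $ss(F)$ meets $\dot T^*_xX$ only in $\gamma^{-1}(p)$. Finally, $\sHom(F,\C_X)_x$ is the de Rham complex of $N$, that is, the Koszul complex of the commuting operators $\partial_1,\dots,\partial_n$ on $N$. One of them is invertible in $\cE_{X,p}$, so this complex is acyclic. This proves (b).

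Essential surjectivity holds because the $t$-structure is locally bounded. The second assertion follows from the first and Theorem \ref{thm:modules}.
\end{proof}

\section{Enhanced microsheaves}\label{sec:enhanced}

\subsection{Filtered coefficients}
Let $\Fil$ be the category of functors $b\mapsto F_b$ from $(\R,\leq)$ to $\C\text{-mod}$, with Day convolution. It is compactly generated. For $a\geq0$ put $F\langle a\rangle_b=F_{a+b}$; there is a natural map $\tau_a:F\to F\langle a\rangle$. The trivial filtration $\C\text{-mod}\to\Fil$ and the underlying complex $|F|=\colim_bF_b$ are symmetric monoidal and preserve colimits. On sheaves they commute with convolution by ordinary kernels and do not enlarge microsupports. They therefore induce morphisms
$$\msh_{\tilde V}\xrightarrow{\ \iota\ }\msh_{\tilde V}(\Fil)\xrightarrow{|\cdot|}\msh_{\tilde V}$$
whose composite is the identity. An object is \emph{torsion} if $\tau_a$ vanishes on it for some $a$.

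\begin{definition}
The sheaf $\Emsh_V$ of \emph{enhanced microsheaves} is the sheafification of the presheaf which assigns to $U\subset V$ the Verdier quotient of $\msh_{\tilde V}(\Fil)(\gamma^{-1}U)$ by its torsion objects.
\end{definition}

The cone of $\tau_a$ is always torsion, and $\colim_a\Hom(T,G\langle a\rangle)=0$ for torsion $T$. As in \cite{GS}, it follows that
\begin{equation}\label{eq:quotient}
\Hom_{\Emsh_{V,p}}(F,G)=\colim_a\Hom_{(\gamma_*\msh_{\tilde V}(\Fil))_p}(F,G\langle a\rangle).
\end{equation}
The functor $|\cdot|$ inverts $\tau_a$, and so descends to $\Emsh_V\to\gamma_*\msh_{\tilde V}$.

\subsection{Enhanced ind-sheaves}
Let $\pi:X\times\R_s\to X$ be the projection, and let $\sigma$ be dual to $s$. An \emph{enhanced sheaf} is a sheaf on $X\times\R$, modulo those microsupported in $\{\sigma\leq0\}$. The tensor product is convolution in $s$, and we write $A\langle a\rangle=\C_{s\geq a}\otimes A$. Let $\C^E$ be the enhanced ind-sheaf defined by the system $\C_{s\geq a}$, $a\to+\infty$.

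Let $\rho:X\to X_{sa}$ be the morphism to the subanalytic site. We view ordinary sheaves as subanalytic sheaves through $\rho_*$, and write $\cO^t_X$ for the tempered holomorphic functions. An enhanced ind-sheaf $B$ has an associated subanalytic sheaf $\Ish(B)$, with $\Hom(G,\Ish B)=\Hom(\pi^*G\otimes\C^E,B)$ for $\R$-constructible $G$. The functor $\Ish$ is lax monoidal \cite{DK21}.

Ito calls an enhanced ind-sheaf \emph{$\C$-constructible} if its cohomology objects have a normal form along the strata of a complex stratification. Roughly, after blowing up and ramifying, they become on sectors finite sums of objects $\C^E\otimes\C_{s+\operatorname{Re}\varphi\geq0}$ with $\varphi$ meromorphic. See \cite{Ito} for the full definition; we use it only through the next theorem.

\begin{theorem}[{\cite[\S\S4.7, 4.9, 9]{DK16}, \cite[Theorem 1.1]{Ito}}]\label{thm:DK}
The enhanced solution functor $\Sol^E$ is an equivalence from $D^b_{hol}(\cD_X)^{op}$ to $\C$-constructible enhanced ind-sheaves. Moreover:
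\begin{enumerate}
\item Locally $\Sol^E(M)=\C^E\otimes A$ for an $\R$-constructible enhanced sheaf $A$. For regular $M$ one can take $A=\Sol(M)\boxtimes\C_{s\geq0}$.
\item If $A$ is supported over a compact subset of $X$, then $\Hom(\C^E\otimes A,\C^E\otimes A')=\colim_a\Hom(A,A'\langle a\rangle)$.
\item $\Ish\Sol^E(M)=\sHom_{\cD_X}(M,\cO_X^t)$, and hence $\rho^{-1}\Ish\Sol^E(M)=\Sol(M)$.
\item $\Sol^E$ commutes with inverse images, with tensor products and, up to shift, with duality. The first two isomorphisms are induced by pullback and multiplication of functions, and so lift the usual morphisms for $\Sol$.
\end{enumerate}
\end{theorem}

We turn an enhanced sheaf $A$ into a filtered sheaf by setting $r(A)_b=\pi_*\sHom(\C_{s\geq-b},A)$. Then $r$ commutes with $\langle a\rangle$ and takes $F\boxtimes\C_{s\geq0}$ to $\iota F$. By (2), we have $|rA|=\rho^{-1}\Ish(\C^E\otimes A)$.

\begin{lemma}[{cf.\ \cite{Sch}}]\label{lem:r}
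The functor $r$ is fully faithful, and $\sH(rA_1,rA_2)$ is the sheaf of morphisms of enhanced sheaves from $q_1^*A_1$ to $q_2^!A_2$.
\end{lemma}

\begin{proof}
Enhanced sheaves may be identified with the sheaves $A$ such that $ss(A)\subset\{\sigma\geq0\}$ and $\pi_*A=0$ \cite{GS}. For these, $r(A)_b=\pi_*(A|_{s<-b})[-1]$. By \cite[\S3.5 and Proposition 5.2.3]{KS}, recording sections over the sets $U\times(-\infty,c)$ is fully faithful on sheaves microsupported in $\{\sigma\geq0\}$. This proves the first claim.

The left adjoint $\ell$ of $r$ is the change of coefficients sending $1\langle a\rangle$ to $\C_{s\geq a}$. It commutes with $q_1^*$ and $q_{2!}$, so $r$ commutes with $q_2^!$. The second claim follows by adjunction from $\ell r=\operatorname{id}$.
\end{proof}

By Theorem \ref{thm:DK}(2), germs of $\R$-constructible enhanced ind-sheaves are the same as germs of $\R$-constructible enhanced sheaves modulo torsion. In a chart at $p$, the assignment $\C^E\otimes A\mapsto rA$ is therefore a triangulated functor from such germs to $\Emsh_{V,p}$. We call it microlocalization.

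\begin{definition}
The subsheaf $\Emsh_{V,\C-c}\subset\Emsh_V$ consists of the objects whose germ at each point is, in some chart, the microlocalization of a $\C$-constructible enhanced ind-sheaf.
\end{definition}

From now on $\Sigma(M)$ denotes the microlocalization of $\Sol^E(M)$. Thus $|\Sigma M|=\Sol(M)$.

\section{The irregular correspondence}

\subsection{Morphisms of finite order}
Take holonomic modules $M_1$ on $X$ and $M_2$ on $Y$. After shrinking, write $\Sol^E(M_i)=\C^E\otimes A_i$, and put $H_a=\sH(rA_1,rA_2\langle a\rangle)$. Let $H^t$ be the colimit of the $H_a$ \emph{as subanalytic sheaves}. Forgetting filtrations gives a morphism $H^t\to\sH(\Sol M_1,\Sol M_2)$. Write $\cR^t$ for the tempered version of $\cR$.

\begin{lemma}\label{lem:tempered}
There is an isomorphism $H^t\cong\Theta(\cR^t)$ under which this morphism becomes
$$\Theta(\cR^t)\to\Theta(\cR)\xrightarrow{\ \kappa\ }\sH(\Sol M_1,\Sol M_2).$$
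\end{lemma}

\begin{proof}
Put $P=\DD M_1\boxtimes M_2$. The coevaluation $\cO_X\to\DD M_1\otimes_\cO M_1$ induces a morphism $c:q_2^*M_2\to P\otimes_\cO q_1^*M_1$ of complexes of $\cD_{X\times Y}$-modules. For any such complex $B$, the assignment $\phi\mapsto(\phi\otimes1)c$ is an isomorphism
\begin{equation}\label{eq:coev}
\begin{split}
\sHom_\cD(P,B)&\xrightarrow{\sim}\sHom_\cD(q_2^*M_2,B\otimes_\cO q_1^*M_1)\\
&=\sHom_{\cD_Y}\big(M_2,\sHom_{\cD_X}(\cO_X,B\otimes_{\cO_X}M_1)\big).
\end{split}
\end{equation}
This is duality for the coherent module $M_1$. For $B=\cO$ and $B=\cO^t$, the last term is $\Theta(\cR)[-2n]$ and $\Theta(\cR^t)[-2n]$ respectively.

Applying $\Sol^E$ to $c$ gives a pairing $\Sol^EP\otimes q_1^*\Sol^EM_1\to q_2^*\Sol^EM_2$. We claim that it identifies $\Sol^EP$ with the internal Hom from $q_1^*\Sol^EM_1$ to $q_2^*\Sol^EM_2$. Indeed, that internal Hom can be written using tensor product and duality, so it lies in the image of $\Sol^E$. It thus suffices to compare morphisms from objects $\Sol^E(B)$. By full faithfulness of $\Sol^E$, this is \eqref{eq:coev}.

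For compactly supported $\R$-constructible $G$, Lemma \ref{lem:r} and Theorem \ref{thm:DK}(2) now give
\begin{align*}
\Hom(G,H^t)=\colim_a\Hom(G,H_a)&=\Hom(\pi^*G\otimes q_1^*\Sol^EM_1,q_2^!\Sol^EM_2)\\
&=\Hom(G,\Ish\Sol^EP[2n]).
\end{align*}
So the natural map $H^t\to\Ish\Sol^EP[2n]=\Theta(\cR^t)$ is an isomorphism.

Any morphism from $H^t$ to an ordinary sheaf factors uniquely through $\rho^{-1}H^t=\Theta(\cR)$. Since $|r(-)|$ is the lax monoidal functor $\rho^{-1}\Ish$, the factorization of our morphism is adjoint to the image of the pairing under that functor. By Theorem \ref{thm:DK}(4), this image is
$$\Sol P\otimes q_1^*\Sol M_1\to\Sol(P\otimes_\cO q_1^*M_1)\xrightarrow{\ c\ }q_2^*\Sol M_2.$$
It sends $\phi\otimes\psi$ to $(1\otimes\psi)\circ(\phi\otimes1)c$, which under \eqref{eq:coev} is the definition of $\kappa$.
\end{proof}

Now suppose that $X$ and $Y$ are the bases of two arbitrary charts at $p$. Regard $\cM_i=\cE\otimes_\cD M_i$ as germs of $\cE_V$-modules. By \eqref{eq:infty}, the assignment $u\mapsto\mRH^\infty|u|$ defines a map
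$$\beta:\Hom^0(\Sigma M_1,\Sigma M_2)\to\Hom^0_{\cE_V^\infty}(\cM_2^\infty,\cM_1^\infty),$$
compatible with composition. By faithful flatness, the target contains $\Hom^0_{\cE_V}(\cM_2,\cM_1)$.

\begin{proposition}\label{prop:key}
\leavevmode
\begin{enumerate}
\item The map $\beta$ is injective, with image $\Hom^0_{\cE_V}(\cM_2,\cM_1)$. For $j<0$ we have $\Hom^j(\Sigma M_1,\Sigma M_2)=0$.
\item If the charts are equal and $M_1$ is $p$-local, then $\Sigma:\Ext^j_\cD(M_2,M_1)\to\Hom^j(\Sigma M_1,\Sigma M_2)$ is bijective for all $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume first that the charts are equal or transverse. Prelli's functor $\rho^{-1}\mhom^{sa}(K,-)$ extends $\mhom(K,-)$ to subanalytic sheaves, and takes $\cO^t$ to $\tmhom(K,\cO)$ \cite[Sections 5 and 6]{Pre}. We use it to extend $\mu_K$. Thus $\mu_K(\cR^t)=\cH_p$ and $\mu_K(\cR)=\cH_p^\infty$.

The stalks of Prelli's functor are filtered colimits of functors $\Hom(G,-)$, with $G$ compactly supported and $\R$-constructible. As $O/\R_+$ is compact, $\mu_K$ commutes with uniformly bounded filtered colimits. It also commutes with $\Theta$, since the $M_i$ locally have finite free resolutions. By \eqref{eq:quotient} and Lemmas \ref{lem:kernel} and \ref{lem:tempered},
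\begin{equation}\label{eq:main}
\Hom(\Sigma M_1,\Sigma M_2)=\colim_a\mu_K(H_a)=\mu_K(H^t)=\Theta(\cH_p)=\Hom_{\cE_V}(\cM_2,\cM_1).
\end{equation}
This gives the vanishing for $j<0$. By Lemma \ref{lem:tempered}, the map $u\mapsto|u|$ is the natural map $\Theta(\cH_p)\to\Theta(\cH_p^\infty)$, followed by $\kappa$.

For (1), it remains to see that $\mRH^\infty(\kappa\phi)=\phi$ for every $\cD_Y$-linear map $\phi:M_2\to\cH_p^\infty\otimes M_1$. Take $m\in M_2$ and write $\phi(m)=\sum h_k\otimes m_k$. Naturality of \eqref{eq:kappa} for $m:\cD_Y\to M_2$ and $m_k:\cD_X\to M_1$ gives
$$ev_m\circ\kappa(\phi)=\sum_k I_{h_k}\circ(\cK\circ ev_{m_k}).$$
The left side is $\mRH^\infty(\kappa\phi)(m)$. By \eqref{eq:glue} and \eqref{eq:infty}, the right side is $\phi(m)$.

For (2), take $K=\C_\Delta$. By Theorem \ref{thm:DK}, the complex $\sHom(\C_\Delta,H^t)_{(x,x)}$ computes $\Ext^*_\cD(M_2,M_1)$, and $\Sigma$ is the natural map from this complex to $\mu_K(H^t)$. With $\cR^t$ in place of $H^t$, that natural map is the inclusion $\cD_{X,x}\to\cE_{X,p}$. For $H^t=\Theta(\cR^t)$ it is therefore isomorphic to
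$$\Hom_\cD(M_2,M_1)\to\Hom_\cD(M_2,\cE_{X,p}\otimes M_1),$$
which is invertible when $M_1$ is $p$-local.

Finally we prove (1) for arbitrary charts. By Lemma \ref{lem:generic}, some third chart is transverse to both and generic for the support of $\cM_1$. In it, $\cM_1=\cE\otimes M_3$ for a holonomic $\cD$-module $M_3$. By the transverse case, the identity of $\cM_1$ lifts to morphisms $\Sigma M_1\to\Sigma M_3$ and $\Sigma M_3\to\Sigma M_1$. They are inverse to each other, since $\beta$ is injective for equal charts. We may thus replace $M_1$ by $M_3$, and are back in the transverse case.
\end{proof}

\subsection{The global equivalence}
Let $\cB\subset\Emsh_V$ consist of the objects locally of the form $\Sigma M$, for some chart and some holonomic module $M$ in degree zero.

\begin{corollary}\label{cor:heart}
There is an equivalence $\mRH^E_V:\cB^{op}\xrightarrow{\sim}\Mod_{hol}(\cE_V)$ with $\mRH_V^E(\Sigma M)=\cE\otimes M$, naturally in $M$. The functor $\iota$ takes $\Perv_V$ to $\cB$, and $\mRH^E_V\circ\,\iota=\mRH_V$.
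\end{corollary}

\begin{proof}
By the vanishing in Proposition \ref{prop:key}(1), $\cB$ is a sheaf of ordinary categories. For $B\in\cB(U)$, the microsheaf $|B|$ is perverse, so $\mRH^\infty|B|$ is defined on all of $U$. A local isomorphism $B\cong\Sigma M$ determines, through \eqref{eq:infty}, a holonomic $\cE_V$-submodule
$$\cE\otimes M\subset\mRH^\infty|B|.$$
By Proposition \ref{prop:key}(1), every morphism in $\cB$ preserves these submodules, whichever charts and local isomorphisms are used. Applied to the identity of $B$, this shows that they agree on overlaps. They therefore define a submodule $\mRH^E_V(B)$, functorial in $B$ and compatible with restriction.

On stalks, this functor is fully faithful by Proposition \ref{prop:key}(1), and essentially surjective by Lemma \ref{lem:generic} and Theorem \ref{thm:finite}. So it is an equivalence.

By Theorems \ref{thm:finite} and \ref{thm:abelian}, an object $\cF$ of $\Perv_V$ is locally $\Sol(M)$ with $M$ regular. Then $\iota\cF=\Sigma M$ by Theorem \ref{thm:DK}(1), and the resulting submodule of $\mRH^\infty(\cF)$ is $\mRH_V(\cF)$.
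\end{proof}

\begin{theorem}[Irregular microlocal Riemann-Hilbert correspondence]\label{thm:irregular}
The subsheaf $\Emsh_{V,\C-c}$ is stable, and $\mRH_V^E$ extends uniquely to an exact equivalence
$$(\Emsh_{V,\C-c})^{op}\xrightarrow{\sim}D_{hol}(\cE_V).$$
Its composite with $\iota$ is the functor of Theorem \ref{thm:regular}. The heart of the induced $t$-structure is $\cB$, and consists of the objects whose underlying microsheaf is perverse.
\end{theorem}

\begin{proof}
Apply Proposition \ref{prop:criterion} with $\cS=\Emsh_V^{op}$ and with $\Phi$ inverse to $\mRH^E_V$. Condition (a) is Corollary \ref{cor:heart}, and (b) is Proposition \ref{prop:key}(2). Thus $\bD(\Mod_{hol}(\cE_V))$ embeds in $\Emsh_V^{op}$ as the subsheaf of objects which are locally values of $\Sigma$. By Theorem \ref{thm:DK}, this subsheaf is $(\Emsh_{V,\C-c})^{op}$. Theorem \ref{thm:modules} now gives the equivalence, and the universal property of $\bD$ gives its uniqueness.

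Since $\iota$ is exact and takes $\Perv_V$ to $\cB$, it takes $\Pmsh^b_{V,\C-c}=\bD(\Perv_V)$ to $\Emsh_{V,\C-c}$. The two resulting functors to $D_{hol}(\cE_V)$ agree on $\Perv_V$ by Corollary \ref{cor:heart}, hence agree.

Lastly, $|\cdot|$ takes $\cB$ to $\Perv_V$, so it is $t$-exact. It kills no nonzero $B\in\cB$, because $\mRH^E_V(B)\subset\mRH^\infty|B|$. It therefore detects the heart.
\end{proof}

This completes the proofs of Theorems \ref{thm:main} and \ref{thm:beilinson-intro}.

\appendix
\section{Recollections on generic position}\label{app}

We prove Theorem \ref{thm:finite}, apart from its last sentence, for which see \cite[Chapter V]{KK}. No novelty is claimed.

Take coordinates $x=(z,t)$ with $p=(0;dt)$, and put $\theta=\partial_t^{-1}$ and $\cO=\cO_{X,0}$. Let $\cL\subset\cM$ be a coherent $\cE(0)$-lattice, with stalk $L$ at $p$. The main point is that $L$ is finite over $\cO$.

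Let $R_\epsilon$ be the commutative Banach algebra of series $\sum_{\alpha,k\geq0}a_{\alpha k}z^\alpha\theta^k$ with finite norm $\sum|a_{\alpha k}|\epsilon^{|\alpha|+k}/k!$. The union $R=\bigcup_\epsilon R_\epsilon$ is a Noetherian local subring of $\cE(0)_p$, with maximal ideal $\mathfrak n=(z,\theta)$. The support $\Lambda$ of $\cM$ is Legendrian, so $t$ is locally constant on $\Lambda\cap\{z=0\}$. By genericity, $\Lambda$ is then finite over the space of $z$. The Weierstrass theorems for microdifferential operators imply that $L$ is finite over $R$; see \cite{SKK} and the finiteness theorem in \cite{KV}.

Choose a minimal surjection $R^d\to L$. Since $[t,\theta^k]=k\theta^{k+1}$, the action of $t$ lifts to an operator $T=[t,-]+A$ on $R^d$, where $A$ is a matrix over $R$. Its constant term $A_0$ is the action of $t$ on $L/\mathfrak nL$, so is nilpotent. Write $(X_1,\dots,X_n)$ for the commuting operators $(z,T)$. On $B_\epsilon=R_\epsilon^d$, the norms of the $z_j$ and of $T-A_0$ tend to zero with $\epsilon$. Hence the $X_j$ can be substituted into any convergent power series with coefficients in $B_\epsilon$, the sum converging in some $B_{\epsilon'}$. In particular $R^d$ is an $\cO$-module.

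The operators $z_j$ and $t^d$ take $\mathfrak n^kL$ to $\mathfrak n^{k+1}L$, so $\bigcap_k(z,t)^kL=0$ by Krull's theorem. The $\C[z,t]$-linear map $R^d\to L$ is therefore $\cO$-linear, and it suffices to show that $R^d$ is finite over $\cO$.

Use the basis $k!\,\theta^k/\epsilon^k$ to identify $B_\epsilon/(z)B_\epsilon$ with $(\ell^1)^d$. There $T$ is the sum of $\epsilon$ times the shift, the commuting nilpotent $A_0$, and a compact operator. So it is Fredholm, and $\sum X_jB_\epsilon$ is closed of finite codimension. Fix a small $\epsilon_0$ and a finite-dimensional complement $W\subset B_{\epsilon_0}$. For $\epsilon\leq\epsilon_0$, the subspace $W+\sum X_jB_\epsilon$ is closed and contains the dense subspace $B_{\epsilon_0}$, so it equals $B_\epsilon$. The family of operators
$$W\oplus B_\epsilon^n\to B_\epsilon,\qquad(w,b_1,\dots,b_n)\mapsto w+\sum_j(X_j-x_j)b_j$$
is thus surjective at $x=0$. A surjection onto $\ell^1$ has a bounded right inverse, and a Neumann series extends this holomorphically to small $x$. So each $b\in B_\epsilon$ can be written $b=w(x)+\sum(X_j-x_j)b_j(x)$. Substituting $x=X$ gives $b\in\cO W$. Hence $R^d=\cO W$, as required.

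It follows that the lattices $\partial_t^kL$, $k\geq0$, form a good filtration of the $\cD_{X,0}$-module $M=\cM_p$. Near $\P^*_0X$, the coherent sheaf defined by its associated graded module is $\cL/\theta\cL$, extended by zero. Thus $M$ is holonomic, and away from the zero section it has the same characteristic cycle as $\cM$. The surjection $\cE_{X,p}\otimes M\to\cM_p$ is therefore bijective, and so is its section $M\to\cE_{X,p}\otimes M$. \qed

\end{document}
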